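\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\par\nobreak\smallskip}

\begin{document}

\begin{abstract}
We prove that if real valued Lipschitz functions on a metric measure space $X$ are differentiable almost everywhere in the sense of Cheeger, then so are Lipschitz maps from $X$ to Hilbert space. No Poincar\'e inequality is assumed. Up to isomorphism, Hilbert spaces are the only Banach spaces with this property. We also show that differentiability passes from a target $W$ to every space with the Radon--Nikodym Property which is crudely finitely representable in $W$. For $1<p<\infty$, we determine exactly which targets inherit it from $\ell_p$.
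\end{abstract}

\title[Differentiability without a Poincar\'e inequality]
{Differentiability of Banach space valued Lipschitz maps without a Poincar\'e inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Throughout, $(X,d,\mu)$ is a complete separable metric space with a locally finite Borel measure, and all Banach spaces are real. An {\em atlas} is a countable family of {\em charts} $(U_\alpha,\ph_\alpha)$, where the measurable sets $U_\alpha$ cover almost all of $X$ and the maps $\ph_\alpha:X\to\R^{k(\alpha)}$ are Lipschitz.

\begin{definition}
A map $f$ from $X$ to a Banach space $V$ is {\em differentiable} at $x\in U_\alpha$ if there is a unique linear map $D_xf:\R^{k(\alpha)}\to V$ with
\begin{equation}\label{diff}
f(y)=f(x)+D_xf\big(\ph_\alpha(y)-\ph_\alpha(x)\big)+o(d(x,y))\,.
\end{equation}
We call $X$ a {\em differentiability space} if it has an atlas for which every Lipschitz function $X\to\R$ is differentiable almost everywhere on each chart. If the same also holds for every Lipschitz map $X\to V$, we call $X$ a {\em $V$-differentiability space}.
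\end{definition}

By the chain rule, the last notion does not depend on the atlas.

Cheeger \cite{Che} showed that PI spaces, that is, doubling spaces with a Poincar\'e inequality, are differentiability spaces. Cheeger and Kleiner \cite{CK} showed that they are $V$-differentiability spaces whenever $V$ has the Radon--Nikodym Property (RNP), meaning that Lipschitz curves in $V$ are differentiable almost everywhere. The weakest hypothesis on $X$ under which such a theorem could hold is that $X$ be a differentiability space. Our main theorem identifies the targets for which this hypothesis suffices.

\begin{theorem}\label{main}
For a Banach space $V$ the following are equivalent.
\begin{enumerate}
\item $V$ is isomorphic to a Hilbert space.
\item Every Lipschitz map from a differentiability space to $V$ is differentiable almost everywhere.
\item Every Lipschitz map from a compact Ahlfors regular differentiability space to $V$ is differentiable almost everywhere.
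\end{enumerate}
\end{theorem}

The implication (1)$\Rightarrow$(2) solves a problem of Caama\~no, Eriksson-Bique and Soultanis \cite[Problem 1.10]{CES}.

One can also start from a target other than $\R$. Recall that $V$ is {\em crudely finitely representable} in $W$ if, for some $D$, every finite dimensional subspace of $V$ is $D$-isomorphic to a subspace of $W$.

\begin{theorem}\label{transfer}
Let $X$ be a $W$-differentiability space. If $V$ has the RNP and is crudely finitely representable in $W$, then $X$ is a $V$-differentiability space.
\end{theorem}

Every Banach space is finitely representable in the separable dual space $W=(\bigoplus_n\ell_\infty^n)_{\ell_2}$, and PI spaces are $W$-differentiability spaces by \cite{GFDA}. Thus the theorem of \cite{CK} is one instance of Theorem \ref{transfer}. In the opposite direction we have the following, where $L_p(W)=L_p([0,1];W)$.

\begin{theorem}\label{converse}
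Let $W\neq0$ be superreflexive. If every compact Ahlfors regular $W$-differentiability space is a $V$-differentiability space, then $V$ is crudely finitely representable in $L_p(W)$ for every $1\le p<\infty$.
\end{theorem}

A Banach space is crudely finitely representable in $\ell_p$, or equivalently in $L_p$ or $L_p(\ell_p)$, if and only if it is isomorphic to a subspace of some $L_p(\nu)$. So Theorem \ref{converse} with $W=\R$ and $p=2$ gives (3)$\Rightarrow$(1) in Theorem \ref{main}. With $W=\ell_p$, Theorems \ref{transfer} and \ref{converse} give:

\begin{corollary}\label{lp}
Let $1<p<\infty$. Every $\ell_p$-differentiability space is a $V$-differentiability space if and only if $V$ is isomorphic to a subspace of some $L_p(\nu)$. For $V=\ell_q$, this happens exactly when $q=p$, $q=2$, or $p<q<2$.
\end{corollary}

We do not determine which targets inherit differentiability from $\ell_1$. For a general superreflexive $W$, we do not know whether the condition in Theorem \ref{converse} is sufficient.

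\head{Outline of the proofs.}

Both positive results rest on Proposition \ref{flat}. It says that on a differentiability space, maps with small values, small derivatives and bounded difference quotients must have small difference quotients at most points.

Given a Hilbert space valued Lipschitz map $f$, we pair it with a Gaussian vector and obtain a random function $u:X\to\R$. Where $f$ is not differentiable, its difference quotients form a noncompact set, so those of $u$ are unbounded. We smooth $u$ at the scale where the expected maximum of its difference quotients reaches a large number $\lambda^2$. By Gaussian concentration, the actual maximum is then comparable to $\lambda^2$. A single scale contributes only $O(1)$, so the derivative of the smoothed function is much smaller. After division by $\lambda^2$, this contradicts Proposition \ref{flat}.

For Theorem \ref{transfer} we approximate $f$ by maps with finite dimensional range, which can be moved into $W$. The logarithmic bound in the extension theorem of Lee and Naor controls the derivatives of the approximations.

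For Theorem \ref{converse} we start from an inequality between weighted sums of distances which holds in $W$ and fails on a finite set $F\subset V$. We label the sheets of a Laakso space by the points of $F$. One side of the inequality is realized by gluing sheets together, and the other by shortcuts between sheets. A $W$-valued map must then spend energy in order to jump across the shortcuts, while a $V$-valued map can do so almost for free.

\head{Relation to earlier work.}

By work of Bate--Li \cite{BL} and Eriksson-Bique \cite{EB}, a space which differentiates all RNP targets is covered, up to a null set, by countably many subsets of PI spaces. It was known that one target, $(\bigoplus_n\ell_\infty^n)_{\ell_1}$, already forces this; see \cite{BL} and \cite[Section 1]{Sch}. By Theorem \ref{transfer}, so does any target containing the spaces $\ell_\infty^n$ uniformly.

Schioppa \cite{Sch} found a differentiability space with no such covering. The work closest to ours is that of Bate and Wald \cite{BW}, who ask when differentiability for one target implies it for another. They construct Ahlfors regular differentiability spaces which fail to differentiate $\ell_q$, for any prescribed $q>2$, and every nonsuperreflexive target. Their spaces do differentiate all $2$-uniformly convex targets, such as $\ell_p$ for $1<p\le 2$. For the examples of \cite{Sch,BW}, Hilbert valued differentiability was derived from the explicit construction. The embedding theorem of \cite{CK} was extended to all differentiability spaces in \cite{CES}, by a method which avoids a general vector valued differentiation theorem.

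Our examples use Laakso's wormholes \cite{Laa}, shortcuts as in \cite{LDLR,BW}, and Schioppa's idea of bounding jumps by energy, which was adapted to uniformly convex targets in \cite{BW}. What is new there is the encoding of an arbitrary metric inequality. The summation over separated scales in Proposition \ref{flat} is a standard device; compare \cite{BS} and \cite[Section 4]{Bate}.

\section{Differentiability spaces}

In Sections 2--4, $X$ is a differentiability space. A metric space is {\em $N$-doubling} if each ball is covered by $N$ balls of half the radius. A {\em piece} is a compact doubling subset of $X$ which has positive measure and lies in one chart $(U,\ph)$. We take $\ph:X\to\R^k$ to be $1$-Lipschitz. We use four known facts.

\smallskip
\noindent{\bf (F1)} If $S\subset X$ is measurable, then for a.e.\ $x\in S$ we have $\dist(y,S)=o(d(x,y))$ as $y\to x$ \cite[Theorem 2.4]{BS}.

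\smallskip
\noindent{\bf (F2)} Countably many pieces cover almost all of $X$; see \cite[Corollary 2.6]{BS} and \cite[Lemma 8.3]{Bate}.

\smallskip
\noindent{\bf (F3)} Let $N\ge2$. A $1$-Lipschitz map from an $N$-doubling subset of a metric space to a Banach space has a $C\log N$-Lipschitz extension to the whole metric space, where $C$ is universal \cite[Theorem 1.6]{LN}.

\smallskip
\noindent{\bf (F4)} Let $f:X\to V$ be Lipschitz, where $V$ has the RNP. For a.e.\ $x\in U$ there are $1$-Lipschitz maps $\gamma_1,\dots,\gamma_k$ into $X$, defined on compact subsets of $\R$ having $0$ as a density point, with these properties: $\gamma_i(0)=x$, the maps $\ph\circ\gamma_i$ and $f\circ\gamma_i$ are differentiable at $0$, and the vectors $(\ph\circ\gamma_i)'(0)$ form a basis of $\R^k$.

\smallskip
Fact (F4) follows from the existence of $k$ independent Alberti representations \cite[Theorem 6.6 and Proposition 2.9]{Bate}, since $f$ is differentiable almost everywhere along each curve fragment. Compare \cite[Theorem 1.5]{CES}.

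Let $K$ be a piece and $v$ a continuous map from $K$ to a Banach space. Put
$$
Mv(x)=\sup_{y\in K\setminus\{x\}}\frac{\|v(y)-v(x)\|}{d(x,y)}\,.
$$
Let $\Lip v(x)$ and $\lip v(x)$ be the upper and lower limits, as $r\to0$, of $r^{-1}\sup_{y\in K\cap B(x,r)}\|v(y)-v(x)\|$. Differentiability of $v$ means (\ref{diff}) with $y\in K$. Suppose $x$ satisfies (F1) for $S=K$. Then, for Lipschitz maps defined on $X$, the values of $\Lip$ and $\lip$ at $x$ and differentiability at $x$ are unaffected by restriction to $K$.

\begin{lemma}\label{liplip}
For a.e.\ $x\in K$ there is $c(x)<\infty$ such that every Banach space valued map $v$ on $K$ which is differentiable at $x$ satisfies
$$
\Lip v(x)\le\|D_xv\|\le c(x)\lip v(x)\,.
$$
\end{lemma}
\begin{proof}
The maps $v$ and $D_xv\circ\ph$ have the same $\Lip$ and $\lip$ at $x$, and for the latter these may be computed in $X$. This gives the first inequality. With $\gamma_i$ as in (F4) for $f=0$, it also gives $\|D_xv((\ph\circ\gamma_i)'(0))\|\le\lip v(x)$ for each $i$.
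\end{proof}

The same computation shows that at such points the uniqueness in (\ref{diff}) is automatic. Next is the usual Stepanov argument.

\begin{lemma}\label{stepanov}
If $X$ is a $W$-differentiability space and $v:K\to W$ is continuous, then $v$ is differentiable at almost every point where $\Lip v<\infty$.
\end{lemma}
\begin{proof}
Since $v$ is bounded, these points are covered by the closed sets $S_L=\{Mv\le L\}$, $L\in\mathbb N$. By (F3), $v|_{S_L}$ has a Lipschitz extension $g:X\to W$. For $y\in K$ we have $\|v(y)-g(y)\|\le C_L\dist(y,S_L)$. By (F1), $D_xg$ is a derivative of $v$ at a.e.\ $x\in S_L$.
\end{proof}

\head{Maps with small derivative.}

\begin{proposition}\label{flat}
Let $K$ be a piece of a $W$-differentiability space, and let $v_n:K\to W$ be continuous. Assume that $v_n\to0$ uniformly, that $\Lip v_n\to0$ in measure, and that $\mu\{Mv_n>L\}\to0$ for some $L<\infty$. Then $Mv_n\to0$ in measure.
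\end{proposition}
\begin{proof}
Otherwise we may assume that $\mu\{Mv_n>\delta\}>\delta$ for all $n$, with $\delta>0$. Put $r_0=1$. Passing to a subsequence, choose $v_n$ and $0<r_n\le r_{n-1}/2$ inductively so that:
\begin{enumerate}
\item $\sup\|v_n\|\le2^{-n}r_{n-1}$.
\item For $x$ outside a set $B_n$ of measure at most $2^{-n}$, we have $Mv_n(x)\le L$, and $\|v_n(y)-v_n(x)\|\le2^{-n}d(x,y)$ whenever $d(x,y)\le r_n$.
\end{enumerate}
The maps $s_N=\sum_{n\ge N}v_n$ are continuous. Almost every $x$ lies in only finitely many $B_n$. Fix such an $x$, and $N$ with $x\notin\bigcup_{n\ge N}B_n$. If $n\ge N$ and $r_n\le d(x,y)\le r_{n-1}$, then using (2) for $m<n$ and (1) for $m>n$ we get
\begin{equation}\label{others}
\sum_{m\ge N,\ m\ne n}\|v_m(y)-v_m(x)\|\le2^{2-N}d(x,y)\,.
\end{equation}
Hence $\Lip s_N(x)<\infty$. In the same way, $\|s_N(y)-s_N(x)\|\le2^{2-N}r_n$ when $d(x,y)\le r_n$, so $\lip s_N(x)\le2^{2-N}$. By Lemmas \ref{stepanov} and \ref{liplip}, it follows that $\Lip s_N(x)\to0$ as $N\to\infty$, for a.e.\ $x$.

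On the other hand, on a set of measure at least $\delta$ we have $Mv_n(x)>\delta$ for infinitely many $n$. For large $n$, (1) and (2) force any $y$ with $\|v_n(y)-v_n(x)\|>\delta d(x,y)$ to satisfy $r_n\le d(x,y)\le r_{n-1}$. So (\ref{others}) gives $\Lip s_N(x)\ge\delta-2^{2-N}$ for large $N$, a contradiction.
\end{proof}

\section{Gaussian projections}

Let $K$ be a piece and $f:K\to\ell_2$ a $1$-Lipschitz map. In this section balls are taken in $K$, and $C$ depends only on the doubling constant of $K$. Let $u(x)=\sum_i\xi_if_i(x)$, where the $f_i$ are the coordinates of $f$ and the $\xi_i$ are independent standard Gaussians. Then
$$
\E|u(x)-u(y)|^2=\|f(x)-f(y)\|^2\le d(x,y)^2\,.
$$
For $r>0$ put
$$
O(x,r)=\sup_{y\in B(x,r)}\frac{|u(y)-u(x)|}{r}\,,\qquad
G(x,r)=\sup_{y\in K}\frac{|u(y)-u(x)|}{d(x,y)+r}\,.
$$
We need three classical facts about Gaussian processes.

\smallskip
\noindent{\bf (G1)} Since $K$ is doubling, Dudley's entropy bound \cite[Theorem 11.17]{LT} shows that $u$ has a continuous version, which we fix, and that $\E\,O(x,r)\le C$.

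\smallskip
\noindent{\bf (G2)} If a continuous centered Gaussian process on a compact space has variances at most $1$, then its supremum has variance at most $1$ \cite[Theorem 5.8]{BLM}. In particular $\operatorname{Var}G(x,r)\le1$.

\smallskip
\noindent{\bf (G3)} By Sudakov's inequality \cite[Theorem 3.18]{LT}, a set $T\subset\ell_2$ with $\E\sup_{t\in T}|\sum_i\xi_it_i|<\infty$ is relatively compact.

\begin{theorem}\label{gauss}
For a.e.\ $x\in K$ we have $\E\,Mu(x)<\infty$.
\end{theorem}

\begin{proof}[Proof of {\rm(1)$\Rightarrow$(2)} in Theorem \ref{main}, using Theorem \ref{gauss}]
By separability, (F1) and (F2), it suffices to differentiate a map $f:K\to\ell_2$ as above. Let $\pi_m$ be the projection to the first $m$ coordinates. At a.e.\ $x\in K$, all the maps $\pi_m\circ f$ are differentiable. Moreover, by Theorem \ref{gauss} and (G3), the set of quotients $(f(y)-f(x))/d(x,y)$, $y\in K\setminus\{x\}$, is relatively compact. Hence $M(f-\pi_m\circ f)(x)\to0$. By Lemma \ref{liplip} the derivatives $D_x(\pi_m\circ f)$ form a Cauchy sequence, and their limit is a derivative of $f$ at $x$.
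\end{proof}

\head{Smoothing at a variable scale.}

The first lemma is deterministic.

\begin{lemma}\label{smooth}
Let $u:K\to\R$ be continuous, let $\rho:K\to(0,\infty)$ be $1$-Lipschitz, and let $\lambda>0$. There is a continuous $\hat u:K\to\R$ with $\sup|\hat u|\le\sup|u|$ such that at each $x$ with $O(x,\rho(x))\le\lambda$, we have $\Lip\hat u(x)\le C\lambda$ and
$$
G(x,\rho(x))-6\lambda\le M\hat u(x)\le5G(x,\rho(x))+C\lambda\,.
$$
\end{lemma}
\begin{proof}
Take a maximal set of points $a\in K$ subject to $d(a,a')\ge(\rho(a)+\rho(a'))/40$ for $a\neq a'$. It is finite, and the balls $B(a,\rho(a)/8)$ cover $K$. Dividing the functions $(1-4d(\cdot,a)/\rho(a))_+$ by their sum gives a Whitney partition of unity $\{\psi_a\}$.

If $\psi_a$ is not identically zero on $B_x=B(x,\rho(x)/4)$, then $d(a,x)\le\frac23\rho(x)$, and so $\rho(a)\ge\rho(x)/3$. By doubling there are at most $C$ such $a$, and each $\psi_a$ is $C/\rho(x)$-Lipschitz on $B_x$.

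Put $\tilde u=\sum_au(a)\psi_a$, and let $\hat u(y)$ be the point of the interval
$$
[\,u(y)-3\lambda\rho(y),\ u(y)+3\lambda\rho(y)\,]
$$
nearest to $\tilde u(y)$. Then $\hat u$ is continuous and lies between $u$ and $\tilde u$, so $\sup|\hat u|\le\sup|u|$.

Suppose $O(x,\rho(x))\le\lambda$, and write $G=G(x,\rho(x))$. For $y\in B_x$, the identity $\tilde u(y)-u(x)=\sum_a(u(a)-u(x))\psi_a(y)$ gives
$$
|\tilde u(y)-u(y)|\le2\lambda\rho(x)\le3\lambda\rho(y)\,,\qquad
|\tilde u(y)-\tilde u(x)|\le C\lambda\,d(x,y)\,.
$$
Thus $\hat u=\tilde u$ on $B_x$, and $\Lip\hat u(x)\le C\lambda$. For every $y\in K$,
$$
\big|(\hat u(y)-\hat u(x))-(u(y)-u(x))\big|\le6\lambda\,(d(x,y)+\rho(x))\,.
$$
For $y\notin B_x$ we have $d(x,y)+\rho(x)\le5d(x,y)$, which gives the upper bound for $M\hat u(x)$. Taking a point $y$ at which the supremum $G$ is attained gives the lower bound.
\end{proof}

\head{The stopping scale.}

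Return to the Gaussian process, and put $w(x,r)=\E\,G(x,r)$. By (G1) and dominated convergence, $w$ is continuous on $K\times(0,\infty)$ and tends to $0$ as $r\to\infty$. As $r$ decreases to $0$, $w(x,r)$ increases to $\E\,Mu(x)$.

\begin{lemma}\label{stop}
Given $\lambda,r_0>0$, there is a nonrandom $1$-Lipschitz function $\rho:K\to[r_0,\infty)$ such that $w(x,\rho(x))\le\lambda^2+1$ for all $x$, and $w(x,\rho(x))\ge\lambda^2$ whenever $w(x,r_0)\ge\lambda^2$.
\end{lemma}
\begin{proof}
Put
$$
\rho(x)=\min\{d(x,x')+r\mid x'\in K,\ r\ge r_0,\ w(x',r)\le\lambda^2\}\,.
$$
This function is $1$-Lipschitz. If $(x',r)$ attains the minimum, then $d(x',y)+r\le d(x,y)+\rho(x)$ for all $y$. Hence
$$
G(x,\rho(x))\le G(x',r)+|u(x)-u(x')|/\rho(x)\,.
$$
Taking expectations proves the upper bound.

Suppose $w(x,\rho(x))<\lambda^2\le w(x,r_0)$. By continuity there is $r\in[r_0,\rho(x))$ with $w(x,r)\le\lambda^2$. This contradicts the definition of $\rho(x)$.
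\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}]
Suppose that $\E\,Mu=\infty$ on a set of measure $2\eta>0$. Put $\lambda_n=2^n$, and choose $r_n>0$ so that the set $S_n=\{x\mid w(x,r_n)\ge\lambda_n^2\}$ has measure at least $\eta$. Let $\rho_n$ be given by Lemma \ref{stop} for $\lambda_n$ and $r_n$. Call $x$ {\em $n$-good} if
$$
O(x,\rho_n(x))\le\lambda_n\quad\text{and}\quad
|G(x,\rho_n(x))-w(x,\rho_n(x))|\le\lambda_n\,.
$$
By (G1) and (G2), a given point fails to be $n$-good with probability at most $C2^{-n}$. By the Borel--Cantelli lemma and Fubini's theorem, we can fix a continuous sample $u$ for which a.e.\ $x$ is $n$-good for all large $n$.

Apply Lemma \ref{smooth} to $u,\rho_n,\lambda_n$, and divide the result by $\lambda_n^2$. We obtain continuous functions $v_n$ with $\sup|v_n|\le4^{-n}\sup|u|$. At $n$-good points,
$$
\Lip v_n\le C2^{-n}\quad\text{and}\quad Mv_n\le5+C2^{-n}\,.
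$$
At $n$-good points of $S_n$ we also have $Mv_n\ge1-7\cdot2^{-n}$. This contradicts Proposition \ref{flat} with $W=\R$.
\end{proof}

\section{Finite representability}

Here we prove Theorem \ref{transfer}. Let $f:X\to V$ be Lipschitz. We may assume that $V$ is separable. On a chart $(U,\ph)$, fix $\gamma_1,\dots,\gamma_k$ as in (F4) at almost every $x$, and define a linear map $A(x):\R^k\to V$ by
$$
A(x)\big((\ph\circ\gamma_i)'(0)\big)=(f\circ\gamma_i)'(0)\,.
$$
For each $\xi\in V^*$ we have $\xi\circ A(x)=D_x(\xi\circ f)$ a.e., so $A$ is measurable by Pettis's theorem. We will show that $A(x)$ is the derivative of $f$ at a.e.\ $x$.

Suppose not. By Lusin's theorem there are $\delta\in(0,1)$ and a piece $K\subset U$ such that $A$ is continuous on $K$ and
\begin{equation}\label{bad}
\Lip\big(f-A(x)\circ\ph\big)(x)>2\delta\quad\text{for a.e. }x\in K\,.
\end{equation}
Removing countably many spheres of measure zero and passing to a compact subset, we may assume that $K$ is totally disconnected. Let $L$ bound the Lipschitz constants of the maps $f-A(x)\circ\ph$, $x\in K$.

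\head{Approximation by maps with finite dimensional range.}

Let $\eps<\delta/2$ run through a sequence tending to $0$. For each $\eps$, partition $K$ into finitely many relatively open and closed sets $P$, with points $x_P\in P$ such that $\|A(x)-A(x_P)\|\le\eps$ on $P$. Fix $P$, and put
$$
h=f-A(x_P)\circ\ph\,,\qquad d_\eps(x,y)=\eps\,d(x,y)+\|h(x)-h(y)\|\,.
$$
Since $\eps d\le d_\eps\le(L+1)d$, every subset of $K$ is $\eps^{-C}$-doubling for $d_\eps$, with $C$ independent of $\eps$ and $P$.

Restrict $h$ to a finite $1/j$-dense subset of $K$, and apply (F3) in $(X,d_\eps)$, taking as target the span of these finitely many values. We get maps $h_j:X\to V$ with finite dimensional range which are $\Lambda$-Lipschitz for $d_\eps$, where $\Lambda=C\log(1/\eps)$. They are $\Lambda(L+1)$-Lipschitz for $d$, and they converge to $h$ uniformly on $K$.

At a.e.\ $x\in P$ every $h_j$ is differentiable, and
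$$
\big\|D_xh_j\big((\ph\circ\gamma_i)'(0)\big)\big\|
\le\Lambda\big(\eps+\|(h\circ\gamma_i)'(0)\|\big)\le2\Lambda\eps\,.
$$
Define a measurable function $\theta_\eps$ on $K$ by setting $\theta_\eps=\sup_j\Lip h_j$ on each $P$. The basis $(\ph\circ\gamma_i)'(0)$ does not depend on $\eps$, and $\Lambda\eps\to0$. Therefore
\begin{equation}\label{theta}
\theta_\eps\to0\quad\text{a.e. on }K\,.
\end{equation}
Put $P_0=\{x\in P\mid\theta_\eps(x)<\delta/2\}$. Averaging removes the factor $\Lambda$ from the Lipschitz bound:

\begin{lemma}\label{average}
For every $\eta>0$ there is a finite convex combination $g$ of the $h_j$ such that $\sup_K\|g-h\|\le\eta$, and $Mg\le L+2$ on $P_0$ outside a set of measure at most $\eta$.
\end{lemma}
\begin{proof}
Fix an integer $N\ge\Lambda(L+1)$, and put $r_0=\eta$. For $i=1,\dots,N$, first choose $g_i$ among the $h_j$ with $\sup_K\|g_i-h\|\le r_{i-1}/2$. Then choose $0<r_i<r_{i-1}$ so that, for $x\in P_0$ outside a set of measure at most $\eta/N$, we have $\|g_i(y)-g_i(x)\|\le d(x,y)$ whenever $y\in K$ and $d(x,y)\le r_i$.

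Let $x\in P_0$ avoid the exceptional sets, and let $y\in K\setminus\{x\}$. Then $\|g_i(y)-g_i(x)\|/d(x,y)\le L+1$ unless $r_i<d(x,y)<r_{i-1}$. This happens for at most one $i$, and for that $i$ the quotient is at most $N$. So $g=\frac1N\sum_ig_i$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Given $\eps$, choose $\eta>0$ smaller than $\eps$ divided by the number of sets $P$, and smaller than a quarter of the distance between any two of them. For each $P$ let $g$ be given by Lemma \ref{average}. By (\ref{bad}),
$$
\Lip(h-g)\ge2\delta-\eps-\delta/2>\delta\quad\text{a.e. on }P_0\,.
$$
Hence there is $\eta'\in(0,\eta)$ such that every $x\in P_0$, outside a set of measure at most $\eta$, has a point $y\in P$ with
$$
\|(h-g)(y)-(h-g)(x)\|>\delta\,d(x,y)+2\eta'\,.
$$
Let $g'$ be given by Lemma \ref{average} for $\eta'$. Define $v_\eps:K\to V$ to be $g'-g$ on each $P$.

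The map $v_\eps$ is continuous and has finite dimensional range. It satisfies $\sup\|v_\eps\|\le2\eta\le2\eps$ and $\Lip v_\eps\le2\theta_\eps$. Its difference quotients between distinct sets $P$ are at most $1$. Thus
$$
\delta<Mv_\eps\le2L+4
$$
on $\{\theta_\eps<\delta/2\}$, outside a set of measure at most $3\eps$. Compose $v_\eps$ with a linear map $T_\eps$ from the span of its range to $W$ satisfying $\|z\|\le\|T_\eps z\|\le D\|z\|$, with $D$ independent of $\eps$. In view of (\ref{theta}), the resulting maps contradict Proposition \ref{flat}.
\end{proof}

\section{Inequalities on finite sets}

From now on $W\ne0$ is superreflexive. By Pisier's theorem \cite{Pis} there are $q\in[2,\infty)$ and $C_W$ such that all $W$-valued martingales $(Y_n)$ satisfy
\begin{equation}\label{cotype}
\sum_n\E\|Y_{n+1}-Y_n\|^q\le C_W\sup_n\E\|Y_n\|^q\,.
\end{equation}
For $W=\R$ one takes $q=2$. In Sections 6 and 7 we prove:

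\begin{theorem}\label{example}
Let $k>q$ be an integer, and suppose that $V$ is not crudely finitely representable in $L_k(W)$. Then there is a compact Ahlfors $(k+1)$-regular $W$-differentiability space, with a single chart of dimension $k$, which is not a $V$-differentiability space.
\end{theorem}

\head{Reduction of Theorem \ref{converse} to Theorem \ref{example}.}

We use a local version of the argument of Kadec and Pe\l czy\'nski \cite{KP}.

\begin{lemma}\label{kp}
If $V$ is crudely finitely representable in $L_k(W)$ and has Rademacher cotype $q'<k$, then it is crudely finitely representable in $L_p(W)$ for $1\le p\le k$.
\end{lemma}
\begin{proof}
It suffices to treat separable $V$. Let $z_1,z_2,\dots$ be unit vectors whose span $E$ is dense. Choose linear maps $T_n$ from the span of $z_1,\dots,z_n$ to $L_k(W)$ with $\|z\|\le\|T_nz\|_k\le D\|z\|$.

Let $\psi_n$ be the probability density proportional to $\sum_{i\le n}2^{-i}\|T_nz_i(\cdot)\|^k$. Replace Lebesgue measure by $\psi_n\,dt$ and $T_n$ by $\psi_n^{-1/k}T_n$. This preserves the $L_k$ norms, and now $\|T_nz_i\|_\infty\le2^{i/k}D$. So $\beta(z)=\sup_n\|T_nz\|_\infty$ is finite for $z\in E$. Along a free ultrafilter, put $|z|=\lim_n\|T_nz\|_1$.

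Suppose that $|z|\ge c\|z\|$ on $E$ for some $c>0$. Then on each finite dimensional subspace of $E$, some $T_n$ satisfies
$$
\tfrac c2\|z\|\le\|T_nz\|_1\le\|T_nz\|_p\le D\|z\|\,.
$$
Since $L_p(\psi_n\,dt;W)$ embeds isometrically in $L_p(W)$, the lemma follows.

Otherwise choose inductively $\eta_j>0$ and unit vectors $y_j\in E$ with $\beta(y_i)\eta_j^{1/k}\le4^{-j}$ for $i<j$, and $|y_j|<2^{-j}\eta_j$. Given $N$, choose $n$ with $\|T_ny_j\|_1<2^{-j}\eta_j$ for $j\le N$. The set $A_j=\{\|T_ny_j(\cdot)\|>2^{-j}\}$ has measure at most $\eta_j$. So in $L_k$, the function $T_ny_j$ is within $2^{1-j}$ of its restriction to $A_j\setminus\bigcup_{j<i\le N}A_i$. These restrictions have disjoint supports. Hence $\|\sum_{j\le N}\pm y_j\|\le DN^{1/k}+2$ for all choices of signs. For large $N$ this contradicts cotype $q'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
By Theorem \ref{example}, $V$ is crudely finitely representable in $L_k(W)$ for every integer $k>q$. By (\ref{cotype}), $W$ has cotype $q$, so $L_k(W)$ has cotype $k$. Thus $V$ has finite cotype, and Lemma \ref{kp} applies for all large $k$.
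\end{proof}

\head{An inequality which distinguishes $V$ from $W$.}

Fix $k$ and $V$ as in Theorem \ref{example}. For a pair $e=\{a,a'\}$ of distinct points of $V$, write $|e|=\|a-a'\|$. For a map $g$, write $\Delta_eg=\|g(a)-g(a')\|$. The next lemma combines the arguments of \cite{HM} and \cite{LLR}.

\begin{lemma}\label{dual}
For every $\eps>0$ there are a finite set $F\subset V$ and integers $b_e,c_e\ge0$, indexed by the pairs $e\subset F$, such that
\begin{equation}\label{ineq}
\sum_eb_e(\Delta_eg)^k\le\sum_ec_e(\Delta_eg)^k\quad\text{for all }g:F\to W\,,
\end{equation}
while $\sum_ec_e|e|^k<\eps\sum_eb_e|e|^k$.
\end{lemma}
\begin{proof}
Suppose that the finite subsets of $V$ embed in $L_k(W)$ with uniformly bounded distortion. Then $V$ embeds bi-Lipschitzly in an ultrapower of $L_k(W)$, which is reflexive. Differentiating the embedding on finite dimensional subspaces shows that $V$ is crudely finitely representable in $L_k(W)$, contrary to assumption.

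So for $D=2/\eps$ there is a finite $F\subset V$ for which the convex cone
$$
\big\{\big((\Delta_eg/|e|)^k\big)_e\ \big|\ g:F\to L_k(W)\big\}
$$
misses the box $\prod_e[1,D]$. Take a nonzero functional $(\lambda_e)$ which is nonpositive on the cone and nonnegative on the box. Then $\sum\lambda_e^+\ge D\sum\lambda_e^-$. The real weights $b_e=\lambda_e^+|e|^{-k}$ and $c_e=\lambda_e^-|e|^{-k}$ satisfy both conclusions. Decrease the $b_e$ and increase the $c_e$ slightly to nonnegative rationals, and clear denominators.
\end{proof}

\section{Laakso spaces with labelled sheets}

Give $Q=[0,1]^k$ the supremum norm. For $j\ge1$, let $Z_j$ be the set of centers of its dyadic subcubes of side $2^{-j}$. The sets $Z_j$ are disjoint, and $Z_1\cup\dots\cup Z_J$ is $2^{-J-1}$-separated.

\head{Patterns.}

Given $\eps>0$, we make the following choices in order, and call the result a {\em pattern}.

\begin{enumerate}
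\item Take $F,b_e,c_e$ from Lemma \ref{dual}. Adding points with zero weights, assume that $|F|=2^m$, and identify $F$ with $\{0,1\}^m$.

\item Choose an integer $h\ge1$ and cubes $Q_e\subset Q$, one for each pair $e$, at distance at least $2^{-h}$ from each other and from $\partial Q$.

\item Let $N_0=|Z_{h+1}\cup\dots\cup Z_{h+m}|$. Multiply all weights by a large integer, so that
\begin{equation}\label{weights}
\sum_ec_e|e|^k+N_0|F|(\diam F)^k\le2\eps\sum_eb_e|e|^k\,.
\end{equation}

\item Choose an integer $h'>h+m$ and, in each $Q_e$, $b_e+c_e$ distinct points of $Z_{h'}$. Call $b_e$ of them {\em shortcut sites} and the other $c_e$ {\em gluing sites}, all of {\em type $e$}.

\item Choose $r>0$ with $r(\diam F+\max_{a\in F}\|a\|)\le2^{-h'-4}$, and small enough for Lemma \ref{energy} below.
\end{enumerate}
Put $\alpha=r^k|F|^{-1}\sum_eb_e|e|^k$. There are at most $2^{kh'}$ sites, so $0<\alpha\le1$.

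\begin{lemma}\label{energy}
If $r$ is small enough in terms of the preceding choices, the following holds. Let $g_a:Q\to W$, $a\in F$, be $1$-Lipschitz. For a site $s$ of type $e=\{a,a'\}$, put $\Delta(s)=\|g_a(s)-g_{a'}(s)\|$. Assume that $\Delta(s)=0$ at gluing sites and $\Delta(s)\le r|e|$ at shortcut sites. Then
$$
\sum_{\text{\rm shortcut sites}}\Delta(s)^k\le C\,\mathcal E\,,\qquad
\mathcal E=\sum_{a\in F}\int_Q\|\nabla g_a\|^q\,,
$$
where $C$ depends only on $k$ and $q$.
\end{lemma}
\begin{proof}
The open cubes $B_s=B(s,2^{-h'-2})$ are disjoint and lie in $Q$. Let $g$ be $1$-Lipschitz, let $g_{B_s}$ be its mean on $B_s$, and put $I=\int_{B_s}\|\nabla g\|^q$. The standard potential estimate gives, for every $t>0$,
$$
\|g(s)-g_{B_s}\|\le C\int_{B_s}\frac{\|\nabla g(z)\|}{|z-s|^{k-1}}\,dz
\le Ct+Ct^{1-k/q}I^{1/q}\,.
$$
Here we used the Lipschitz bound where $|z-s|\le t$, and H\"older's inequality and $q<k$ elsewhere. Optimizing in $t$ gives $\|g(s)-g_{B_s}\|^k\le CI$.

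Let $\bar g(a)$ be the mean of $g_a$ on $Q$. By the Poincar\'e inequality on $Q$, $\|(g_a)_{B_s}-\bar g(a)\|\le C'\mathcal E^{1/q}$, where $C'$ denotes constants depending on choices (1)--(4). For $s$ of type $e$, put $\delta_s=|\Delta(s)-\Delta_e\bar g|$. The two estimates give
$$
\sum_s\delta_s^k\le C\mathcal E+C'\mathcal E^{k/q}\,.
$$
Since $k>q$, there is $\eta>0$, independent of $r$, such that $C'\mathcal E^{k/q}\le\mathcal E$ when $\mathcal E\le\eta$.

At gluing sites $\Delta_e\bar g=\delta_s$. So by (\ref{ineq}) and Minkowski's inequality,
$$
\Big(\sum_{\text{shortcut sites}}\Delta(s)^k\Big)^{1/k}
\le\Big(\sum_ec_e(\Delta_e\bar g)^k\Big)^{1/k}+\Big(\sum_s\delta_s^k\Big)^{1/k}
\le2\Big(\sum_s\delta_s^k\Big)^{1/k}.
$$
This proves the lemma when $\mathcal E\le\eta$. When $\mathcal E>\eta$ it is trivial, provided that $r^k\sum_eb_e|e|^k\le\eta$.
\end{proof}

For each $i\ge1$, take a pattern with $\eps=2^{-i}$ and repeat it $\lceil1/\alpha\rceil$ times. This produces a sequence of patterns, indexed by a {\em level} $n\ge1$, with
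\begin{equation}\label{sums}
\sum_n\alpha_n=\infty\,,\qquad\sum_n\eps_n\alpha_n<\infty\,.
\end{equation}
We omit the index $n$ from the data of a pattern when the level is clear.

Define integers $0=j_1<j_2<\cdots$ inductively, and put $\ell_n=2^{-j_n}$. At level $n$, write $\rho_e=r\ell_n|e|$. Take $j_{n+1}>j_n+h'$ so large that
\begin{equation}\label{scales}
\ell_{n+1}\le\min_e\rho_e\,,\qquad(\ell_{n+1}/\ell_n)^k\sum_eb_e\le2^{-n}\,.
\end{equation}
Place a rescaled copy of the $n$th pattern in every dyadic cube of side $\ell_n$. The resulting {\em sites of level $n$} lie in $Z_{j_n+h'}$.

\head{The space.}

Let $\Omega=\{0,1\}^{\mathbb N}$, with the uniform product measure $\mathbb P$. Put $|\om-\om'|=2^{-j}$, where $j$ is the length of the longest common initial word. A {\em cylinder of depth $j$} is obtained by prescribing the first $j$ digits. Let $d_0$ be the maximum metric on $Q\times\Omega$.

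The {\em $n$th label} $a_n(\om)\in F$ is the word formed by the digits in positions $j_n+h+1,\dots,j_n+h+m$. Note that
\begin{equation}\label{label}
a_n(\om)\ne a_n(\om')\quad\Longrightarrow\quad|\om-\om'|\ge16\,r\ell_n\diam F\,.
\end{equation}
Let $\tau_j:\Omega\to\Omega$ flip the $j$th digit. For a site $s$ of level $n$ and type $\{a,a'\}$, let the {\em swap} $\sigma_s:\Omega\to\Omega$ exchange the values $a$ and $a'$ of the $n$th label, and change nothing else. We introduce three kinds of {\em links}:
\begin{itemize}
\item {\em wormholes} from $(z,\om)$ to $(z,\tau_j\om)$, for $z\in Z_j$, of cost $0$;
\item {\em gluings} from $(s,\om)$ to $(s,\sigma_s\om)$, for gluing sites $s$, of cost $0$;
\item {\em shortcuts} from $(s,\om)$ to $(s,\sigma_s\om)$, for shortcut sites $s$ of type $e$, of cost $\rho_e$.
\end{itemize}
A {\em chain} is a finite sequence of steps. Each step is either a link or an {\em ordinary step} between any two points, whose cost is their $d_0$-distance. Let $d$ be the infimum of the total costs of chains.

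Let $X$ be the metric quotient of $(Q\times\Omega,d)$, and let $\mu$ be the image of the product of Lebesgue measure and $\mathbb P$. Then $X$ is compact, and $\ph(z,\om)=z$ is $1$-Lipschitz. Each {\em sheet} $Q\times\{\om\}$ is isometric to $Q$.

The links which affect a given digit lie over finitely many points of $Q$. So the quotient map is injective off the null set lying over $\bigcup_jZ_j$, and we may identify $X$ and $Q\times\Omega$ as measure spaces.

\begin{lemma}\label{eight}
Let $J\ge0$ and $t=2^{-J-3}$. The chains of cost less than $t$ starting at a given point visit, in total, at most $8$ cylinders of depth $J$. Consequently $X$ is Ahlfors $(k+1)$-regular.
\end{lemma}
\begin{proof}
The chains stay over a set $B\subset Q$ of diameter less than $2^{-J-1}$, and their ordinary steps do not change the first $J$ digits. The set $B$ contains at most one point of $Z_1\cup\dots\cup Z_J$. This point carries one flip $\tau_j$ and at most one swap $\sigma'$, and $\sigma'$ acts on digits before the $j$th.

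Any other link over $B$ which affects the first $J$ digits is a swap of a level $n$ with $j_n+h_n<J<j_n+h_n'$. This condition determines $n$, which is later than the level of $\sigma'$. It also implies that $B$ meets at most one of the rescaled cubes $Q_e$ of level $n$. So all these swaps have the same type. The changes they make in the first $J$ digits are therefore given by a single transposition $\sigma''$ of two values of the $n$th label, truncated at digit $J$.

The group generated by $\tau_j$ and $\sigma''$ has orbits of size at most $4$. Indeed, they commute if $j$ is not a position of the $n$th label, and otherwise $\sigma''$ joins at most two $\tau_j$-orbits of truncated labels. The involution $\sigma'$ commutes with both. This gives the bound $8$.

It follows that $\mu(B(x,t))\le Ct^{k+1}$. The reverse inequality holds because $d\le d_0$.
\end{proof}

\section{Lipschitz maps on the examples}

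The two propositions of this section complete the proof of Theorem \ref{example}, and hence those of Theorems \ref{converse} and \ref{main}.

\head{Maps to $V$.}

\begin{proposition}\label{nondiff}
There is a continuous map $f:X\to V$ such that, at almost every point, $\Lip f<\infty$ and $f$ is not differentiable with respect to $\ph$.
\end{proposition}
\begin{proof}
Put $f_n(z,\om)=r\ell_n\,a_n(\om)$, with the following modification. Suppose that a link of cost zero over a point $s$ changes the $n$th label from $a$ to $a'$, and let $e=\{a,a'\}$. On the {\em bump} $\{|z-s|\le\rho_e,\ a_n(\om)=a\}$, put instead
$$
f_n(z,\om)=r\ell_n\Big(a+\frac12\Big(1-\frac{|z-s|}{\rho_e}\Big)(a'-a)\Big)\,.
$$
By the choice of $r$, the bumps are disjoint. They also avoid the points lying over the closed $r\ell_n\diam F$-neighborhood of the shortcut sites of level $n$.

We have $\|f_n\|\le\ell_n$. By (\ref{label}), $f_n$ is $1$-Lipschitz for $d_0$. It changes by at most $\rho_e$ across a shortcut of level $n$ and type $e$, and it does not change across any other link. So $f_n$ is $1$-Lipschitz on $X$. Put $f=\sum_nf_n$.

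Let $D_n$ be the union of the bumps of level $n$, with their radii doubled. These are centered at gluing sites or at points of $Z_{j_n+h+1}\cup\dots\cup Z_{j_n+h+m}$. So by (\ref{weights}),
$$
\mu(D_n)\le(4r)^k\Big(\frac2{|F|}\sum_ec_e|e|^k+N_0(\diam F)^k\Big)
\le4^{k+1}\eps_n\alpha_n\,.
$$
By (\ref{scales}) and (\ref{label}), a chain of cost less than $\ell_{n+1}$ starting at $x\notin D_n$ neither changes the $n$th label nor enters a bump of level $n$. Thus $f_n$ is constant on $B(x,\ell_{n+1})$.

By (\ref{sums}), almost every $x$ lies outside $\bigcup_{n\ge N}D_n$ for some $N$. Let $\ell_{n+1}\le d(x,y)<\ell_n$, with $n\ge N$. The terms $f_i$ with $N\le i<n$ agree at $x$ and $y$, and those with $i>n$ contribute at most $4\ell_{n+1}$. Hence $\Lip f(x)\le N+4$.

For each shortcut site $s$ of level $n$ and type $e$, choose a dyadic cube $R_s\ni s$ with side in $(\rho_e/2,\rho_e]$. Let $E_n$ be the union of the sets $R_s\times\{a_n\in e\}$. Then $\mu(E_n)\ge2^{-k}\alpha_n$. Make the same choices in each cube of side $\ell_n$. By (\ref{scales}), $E_n$ then depends only on the binary digits of $z$ and $\om$ in positions $j_n+1,\dots,j_{n+1}$. So the $E_n$ are independent, and by (\ref{sums}) almost every $x$ lies in infinitely many of them.

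If $x=(z,\om)\in E_n$ and $z\in R_s$, then $y=(z,\sigma_s\om)$ satisfies
$$
\ph(y)=\ph(x)\,,\qquad d(x,y)\le3\rho_e\,,\qquad\|f(y)-f(x)\|=\rho_e\,.
$$
Since this happens for infinitely many $n$, (\ref{diff}) fails at $x$.
\end{proof}

\head{Maps to $W$.}

\begin{proposition}\label{wdiff}
Every Lipschitz map $u:X\to W$ is differentiable almost everywhere with respect to $\ph$.
\end{proposition}

Granting this, $X$ is a $W$-differentiability space and is itself a piece. By Proposition \ref{nondiff} and Lemma \ref{stepanov}, it is not a $V$-differentiability space.

Assume that $u$ is $1$-Lipschitz. Since $W$ is reflexive, the derivative $\nabla u$ along the sheets exists almost everywhere. For a shortcut site $s$, put
$$
\Delta(s,\om)=\|u(s,\om)-u(s,\sigma_s\om)\|\,.
$$
Let $\nu$ be the image in $X$ of the measure $\sum_s\delta_s\otimes\Delta(s,\om)^k\,d\mathbb P(\om)$, where $\delta_s$ is the Dirac mass and the sum is over the shortcut sites of all levels.

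\begin{lemma}\label{finite}
The measure $\nu$ is finite.
\end{lemma}
\begin{proof}
Let $u_n(z,\om)$ be the mean of $u(z,\cdot)$ over the cylinder of depth $j_n$ containing $\om$. Then $(\nabla u_n)$ is a bounded martingale with values in $W^k$.

A swap of level $n$ preserves $\mathbb P$, leaves $u_n$ unchanged, and permutes the cylinders of depth $j_{n+1}$. Fix a dyadic cube of side $\ell_n$, and fix all digits of $\om$ outside the $n$th label. Then $(u_{n+1}-u_n)/2$ defines a family of maps indexed by $F$. After rescaling, it satisfies the hypotheses of Lemma \ref{energy}, and both sides of the conclusion scale by $\ell_n^k$. Divide by $|F|$, sum over the cubes, and average over the fixed digits. This gives
$$
\sum_{s}\int\|u_{n+1}(s,\om)-u_{n+1}(s,\sigma_s\om)\|^k\,d\mathbb P
\le C\int\|\nabla u_{n+1}-\nabla u_n\|^q\,d\mu\,,
$$
where $s$ runs over the shortcut sites of level $n$, and $C$ is independent of $n$.

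There are $\ell_n^{-k}\sum_eb_e$ such sites, and $\|u-u_{n+1}\|\le\ell_{n+1}$. So by (\ref{scales}), level $n$ contributes to $\nu(X)$ at most
$$
C\int\|\nabla u_{n+1}-\nabla u_n\|^q\,d\mu+C2^{-n}\,.
$$
By (\ref{cotype}) these quantities are summable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{wdiff}]
The finite measure $\nu$ is singular with respect to the Ahlfors regular measure $\mu$. Hence almost every $x=(z,\om)$ has $z\notin\partial Q$, is a Lebesgue point of $\nabla u$, and satisfies
\begin{equation}\label{singular}
\nu(B(x,t))=o(t^{k+1})\,.
\end{equation}
Fix such an $x$. Put $v=u-\nabla u(x)\circ\ph$, and let $L$ be its Lipschitz constant. We will show that the oscillation of $v$ on $B(x,t)$ is $o(t)$ for $t=2^{-J-3}$, $J\to\infty$. This suffices, since restriction to a sheet shows that the derivative is unique.

Let $R$ be the closed cube of radius $2^{-J}$ about $z$. Let $S$ be one of the at most $8$ cylinders given by Lemma \ref{eight}. Then $R\times S\subset B(x,10t)$, so the mean of $\|\nabla v\|$ over $R\times S$ tends to zero.

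{\em Oscillation on a sheet.} Fix $i\ge1$. Each cylinder of depth $J+i$ in $S$ contains a point $\om'$ for which the mean of $\|\nabla v(\cdot,\om')\|$ over $R$ is at most $2^io(1)$. By the Poincar\'e inequality on $R$ and the Lipschitz bound, $v(\cdot,\om')$ has oscillation $o(t)$ on $R$. So for every $\om'\in S$ this oscillation is at most $o(t)+2L2^{-J-i}$. Since $i$ is arbitrary, it is $o(t)$ uniformly in $\om'\in S$.

{\em Oscillation on $R\times S$.} The cube $R$ contains a point of $Z_j$ for each $j>J$, and $v$ does not change across wormholes. Changing the digits $J+1,\dots,J+i$ one at a time, we find that the oscillation of $v$ on $R\times S$ is at most $(i+1)\,o(t)+L2^{-J-i}$. So it too is $o(t)$.

{\em Jumps.} Fix $\delta\in(0,1)$. Suppose that $\Delta(s,\om')\ge\delta t$ for a shortcut site $s$, of level $n$ and type $e$, with $(s,\om')\in B(x,t)$. Then $\delta t\le\rho_e$. If $|\om''-\om'|\le\delta t/4$, then by (\ref{label}) the points $\om'$ and $\om''$ have the same $n$th label. Thus $|\sigma_s\om''-\sigma_s\om'|=|\om''-\om'|$, and $\Delta(s,\om'')\ge\delta t/2$. It follows that
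$$
\nu(B(x,2t))\ge(\delta t/2)^k\cdot\delta t/8\,.
$$
For small $t$ this contradicts (\ref{singular}). Links preserve $\ph$, so $v$ changes by $o(t)$ across every link starting in $B(x,t)$.

Finally, $B(x,t)$ is covered by the at most $8$ sets $R\times S$, and these are connected to one another through links starting in $B(x,t)$. Hence the oscillation of $v$ on $B(x,t)$ is $o(t)$.
\end{proof}

\end{document}
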